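\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\T{\mathcal{T}}
\def\B{\mathcal{B}}
\def\E{\mathcal{E}}
\def\Cox{\hfill \Box}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Primitive Galois groups]{Primitive Galois groups can be computed
in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the primitive case of a problem posed in H.\,W.\ Lenstra's 1992
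survey~\cite{Len92}, that of computing Galois groups in polynomial time.
Given a polynomial over a number field whose Galois group is primitive,
a deterministic algorithm finds generators for the group, as permutations
of the roots, in polynomial time.  For an arbitrary polynomial of degree
$n$ we find the nonabelian composition factors of the Galois group in
polynomial time, and the group itself in time $2^{O(n)}$ times a
polynomial.  No form of the Riemann hypothesis is assumed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
How long does it take to find the Galois group of a polynomial?  If one
only wishes to confirm that it is the full symmetric group, there is a
fast method.  A factorization modulo a prime reveals the cycle type of one
element of the group, and a few cycle types usually leave no other
possibility.  Pemantle, Peres and Rivin~\cite{PPR16} showed that the cycle
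types of four random permutations force transitivity with probability
bounded away from zero, and Eberhard, Ford and Green~\cite{EFG17} showed
that three do not.  The speed of this method on a given polynomial rests
on an effective Chebotarev theorem.  More seriously, when the group is not
symmetric, the method does not say what it is.  That is the question we
take up.

Throughout, $K \subset \C$ is a number field, $f \in K[x]$ is squarefree
of degree $n$, and $\ell \geq n$ is the number of bits in the description
of $K$ and $f$.  Let $\Omega$ be the set of complex roots of $f$, each
named by a rational approximation, and let $G \leq \Sym(\Omega)$ be the
Galois group.  To {\bf compute} $G$ is to list permutations of $\Omega$
that generate it.  Two classical results frame the problem.

\begin{thm}[Landau~\cite{Lan85}] \label{th:landau}
The group $G$ can be computed in time $(|G| + \ell)^{O(1)}$.
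\end{thm}

\begin{thm}[Landau and Miller~\cite{LM85}] \label{th:LM}
One can decide in time $\ell^{O(1)}$ whether $G$ is solvable.
\end{thm}

Lenstra~\cite[Section~3]{Len92} asked whether $G$ can be computed in time
$\ell^{O(1)}$.  The best general bound that we know of in the literature
is still $2^{O(n \log n)} \ell^{O(1)}$, from Theorem~\ref{th:landau}.  The
algorithms used in practice~\cite{Sta73,FK14} come with no polynomial
bound.

Polynomial time has been reached for particular properties of $G$.  One
can recognize the symmetric and alternating groups~\cite{Len92,Riv13}.
Arvind and Kurur~\cite{AK06} test nilpotence, and find the primes dividing
$|G|$ when the nonabelian composition factors have bounded order.  Under
the generalized Riemann hypothesis they also compute abelian Galois groups
in randomized polynomial time~\cite{AK03}.  Even doubly transitive groups
have resisted.  Lenstra reports that Kantor can name the socle of such a
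group, but that finding the group itself runs into the problem of detecting
normal subgroups of prime index.

\subsection{Main results}
All of our algorithms are deterministic.  Recall that $G$ is primitive
when $f$ is irreducible and there is no field strictly between $K$ and
$K(\omega)$, for $\omega \in \Omega$.  This is so, for example, for every
irreducible polynomial of prime degree.

\begin{thm}[Main result] \label{th:main}
In time $\ell^{O(1)}$ one can decide whether $G$ is primitive and, if it
is, compute $G$.
\end{thm}

The proof uses the following theorem, on sets of size $O(\log n)$.

\begin{thm}[arbitrary groups] \label{th:exp}
For every $f$, the group $G$ can be computed in time $2^{O(n)}\ell^{O(1)}$.
\end{thm}

Every permutation group is built from primitive ones, so
Theorem~\ref{th:main} has consequences for all polynomials.  The next
result contains Theorem~\ref{th:LM}, which decides whether the list of
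factors is empty.

\begin{thm}[composition factors] \label{th:factors}
For every $f$, one can find in time $\ell^{O(1)}$ the primes dividing
$|G|$, and the nonabelian composition factors of $G$ with their
multiplicities.
\end{thm}

We do not settle Lenstra's problem for imprimitive groups.  In particular,
we cannot count the abelian composition factors in polynomial time.  Our
proofs use the classification of finite simple groups, and the exponents
are far too large for practical use.

\subsection{Discussion}
By factoring resolvents one can find the orbits of $G$ on tuples of roots
of any bounded length (see~\cite{SM85,Len92}).  If some such tuple has
trivial stabilizer, this determines $G$.  The difficulty lies with the
other primitive groups, such as affine groups, classical groups acting on
subspaces, and wreath products.  These have too many elements to list, and
their orbits on short tuples do not determine them.  For instance, all
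groups between $\F_q^m \rtimes SL_m(q)$ and $\F_q^m \rtimes GL_m(q)$ have
the same orbits on $m$-tuples.

We show that once a bounded number of roots are fixed, what remains of a
primitive group is controlled by one set of size $O(\log n)$ and by some
sets and vector spaces on which full alternating or classical groups act
independently.  On the latter, any two bases are related by a Galois
automorphism, provided that an invariant such as a determinant or a spinor
norm agrees.  We express each of these invariants through determinants of
constituents of a permutation representation, and evaluate those by
Wronskians.  In outline:

\begin{quote}
{\bf Algorithm:} Guess a decomposition of $\Omega$ as a Cartesian product,
a bounded number of roots, and a few orbits in each coordinate.  Treat the
small orbits by the method of Theorem~\ref{th:exp}.  In the large ones,
choose bases greedily and compare Wronskians.  There are polynomially many
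guesses, and each one that is not discarded yields a group containing $G$.
Output the smallest.
\end{quote}

Several ingredients are borrowed.  Trees of blocks were brought to this
subject by Landau and Miller, and relative invariants are the basis of
Stauduhar's method.  The tuples in Section~\ref{sec:structure} adapt
constructions of small bases, as in~\cite{LS02,HLM19}.  The operator in
Lemma~\ref{lem:det} comes from the Weil representation.
Lemma~\ref{lem:kernel} is a relative of Babai's unaffected stabilizer
theorem~\cite{Bab16}.

\section{Computations with Galois sets} \label{sec:sets}

Subscripts on a group denote stabilizers, and logarithms are to base~2.
Permutation groups are given by generators, and we use the standard
polynomial-time algorithms for them~\cite{Ser03} without comment.

Let $\Gamma = \Gal(\overline{\Q}/K)$.  A {\bf Galois set} is a finite
$\Gamma$-set, given as a list, together with an equivariant injection into
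the algebraic integers.  The image of an element is its {\bf code}, and is
given by its minimal polynomial and an isolating approximation.  The action
of $\Gamma$ is not part of the data, but its orbits can be found in
polynomial time by factoring over $K$~\cite{LLL82,Lan85}.  After scaling
the roots by an integer, $\Omega$ is a Galois set.

\begin{lem} \label{lem:code}
Let $X$ be a finite $\Gamma$-set, given as a list, and let $\pi$ be an
equivariant injection from $X$ to vectors of $k$ algebraic integers.
Suppose the entries can be approximated to any precision in polynomial
time, and all their conjugates have modulus at most $2^h$.  Then $X$ can be
made a Galois set in time polynomial in $|X|$, $k$, $h$ and the size of $K$.
\end{lem}

\noindent{\sc Proof:}
For some positive integer $t \leq k|X|^2$ the numbers
$\sum_i \pi_i(x) t^i$, $x \in X$, are distinct.  For each $t$ in this range
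they have degree at most $|X|[K:\Q]$ and polynomially bounded logarithmic
height.  By~\cite{KLL88} we can recover their minimal polynomials from
approximations, and so test them for equality.  Try every $t$.
$\Cox$

A tuple is described by the vector of its codes, and a set by the
coefficients of the monic polynomial whose roots are its codes.  Call
anything built from elements of Galois sets by forming tuples and sets,
nested to a bounded depth, an {\bf object}.  By Lemma~\ref{lem:code}, every
listed, $\Gamma$-invariant family of objects can be made a Galois set, and
split into orbits, in polynomial time.  In particular, for $s$ in a Galois
set, we can find the orbits of $\Gamma_s$ on tuples of bounded length.

The next lemma supplies information that such orbits miss.  For
$J \leq \Sym(D)$, let $J^\circ$ be the normal subgroup of elements that have
determinant~1 on every $J$-submodule of $\C^D$.

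\begin{lem}[orientations] \label{lem:orient}
Given $J \leq \Sym(D)$, one can decide in polynomial time whether
$|J:J^\circ| \leq |D|$, and if so compute $J^\circ$.  Suppose this is so.
Let $Z$ and $X$ be Galois sets, and for each $s \in Z$ let an injection
$\psi_s : D \to X$ be given, with $g\psi_s J = \psi_{gs} J$ for all
$g \in \Gamma$.  Then the pairs $(s, \psi J^\circ)$ with $\psi \in \psi_s J$
can be made a Galois set in polynomial time.
\end{lem}

\noindent{\sc Proof:}
We first split $\C^D$ by the familiar device of a generic commuting matrix
(compare~\cite{BR90}).  The orbits of $J$ on $D^2$ give a real basis
$B_1, B_2, \ldots$, with entries in $\Z[i]$, for the Hermitian matrices
commuting with $J$.  Suppose such a matrix $B$ has a reducible eigenspace.
Some $B_j$ has a nonscalar compression to that eigenspace, so $B + tB_j$ has
more distinct eigenvalues than $B$ for small real $t \neq 0$.  The number of
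distinct eigenvalues is the rank of the matrix
$(\tr (B+tB_j)^{a+b})_{0 \leq a,b < |D|}$, whose minors have degree less than
$2|D|^2$ in $t$.  Hence some positive integer $t \leq 2|D|^2$ also increases
this number.  Starting from $B = 0$, at most $|D|$ such steps produce a
matrix whose eigenspaces $L$ are all irreducible.

Now $J^\circ$ is the kernel of $h \mapsto (\det h|_L)_L$.  List the image of
this homomorphism, stopping if it has more than $|D|$ elements.  Schreier's
lemma then gives $J^\circ$.

Each $L$ has a computable basis $b_1, \ldots, b_r$ whose entries are
integers of a number field $\Q(\theta)$ of degree at most $2|D|$, with
$\theta$ integral.  Identify elements of $X$ with their codes.  For an
injection $\psi : D \to X$, let $F_L(\psi)$ be the Wronskian of the
polynomials
$$\sum_{x \in D} b_k(x) \prod_{x' \neq x} (t - \psi(x')), \qquad
  1 \leq k \leq r .$$
They are linearly independent by Lagrange interpolation, so $F_L(\psi)$ is
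a nonzero polynomial in $t$.  Replacing $\psi$ by $\psi h$ amounts to
replacing $b_k$ by $hb_k$, whence
\begin{equation} \label{eq:wr}
F_L(\psi h) = \det(h|_L) \, F_L(\psi) \qquad (h \in J).
\end{equation}
Attach to $(s, \psi J^\circ)$ the code of $s$ and the coefficients of all the
polynomials
$$\sum_\sigma \sigma(\theta)^k F_{\sigma L}(\psi), \qquad
  0 \leq k < [\Q(\theta):\Q],$$
where $\sigma$ runs over the embeddings of $\Q(\theta)$ and $\sigma L$ has
the conjugate basis.  This vector is well defined by~\eqref{eq:wr}, because
each $\sigma L$ is a submodule.  It determines every $F_L(\psi)$, and so it
determines the pair.  The coefficients are fixed polynomials over $\Z$ in
the numbers $\psi(x)$, so the vector is equivariant.  Being given by
determinants of polynomial size, they satisfy the remaining hypotheses of
Lemma~\ref{lem:code}.
$\Cox$

\section{Decorated trees and the proof of Theorem~\ref{th:exp}}
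\label{sec:trees}

We prove a relative version.  Theorem~\ref{th:exp} is the case in which $Z$
is a point and $A_z = \Omega$.

\begin{prop} \label{pr:transport}
Let $Z$ and $X$ be Galois sets and let $z \mapsto A_z \subseteq X$ be a given
equivariant family with $|A_z| \leq a$.  Put
$$\T(z,z') := \{ g|_{A_z} : g \in \Gamma, \ gz = z' \} .$$
In time $2^{O(a)}$ times a polynomial in the size of the input, one can find
generators for each group $\T(z,z)$ and a member of each nonempty
$\T(z,z')$.
\end{prop}

We use three known facts.  A primitive group of degree $d$ not containing
$\Alt(d)$ has order at most $4^d$~\cite{PS80}.  A group of degree $d \geq 9$
contains $\Alt(d)$ if and only if it is 6-transitive~\cite{Cam81}.  For
$d \geq 9$, a proper subgroup of $\Alt(d)$ of index less than $\binom{d}{2}$
is a point stabilizer~\cite[Theorem~5.2A]{DM96}.  We also use the following
remark, which holds because $[N,N'] \leq N \cap N'$ for normal subgroups
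$N, N'$.
\begin{quote}
$(*)$ \ Let $\rho$ map a group onto a nonabelian simple group.  If $\rho$
kills the intersection of finitely many normal subgroups, then it kills one
of them.
\end{quote}

A {\bf tree} on $A_z$ is a family of nonempty subsets, called nodes, any two
of them nested or disjoint, that includes $A_z$ and all singletons.  Each
internal node $v$ has $d_v \geq 2$ children, and $\sum_v (d_v - 1) < a$.  An
internal node may be {\bf ordered}, by a linear order of its children, or
{\bf oriented}, by such an order modulo even permutations.  A {\bf state}
$s$ consists of $z$ and a tree on $A_z$ with some of these decorations.  Let
$P_v$ be the group induced by $\Gamma_{s,v}$ on the children of $v$.

Make the subsets of the sets $A_z$ into a Galois set, once and for all.  An
orientation is described by $\prod_{i<j}(u_i - u_j)$, where the $u_i$ are
the codes of the children.  Thus Lemma~\ref{lem:code} applies to listed
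invariant families of states.

\begin{lem} \label{lem:state}
Within the time allowed one can find, for each $z$, a state $s$ over $z$ and
list its orbit, in such a way that every internal node $v$ is either ordered,
or oriented with $d_v \geq 9$ and $P_v = \Alt(d_v)$.
\end{lem}

\noindent{\sc Proof:}
Start with the undecorated tree consisting of $A_z$ and the singletons.  As
long as possible, choose an unordered internal node $v$ to which one of the
following rules applies, and use the first rule that does.
\begin{enumerate}
\item Suppose some orbit of $P_v$ on pairs of distinct children is a
disconnected graph on the set of children.  Insert the unions of its
components as nodes, and erase any orientation of $v$.  Do the same at every
node of $\Gamma_s v$, using the conjugate graphs.
\item Suppose $d_v \leq 8$ or $P_v$ does not contain $\Alt(d_v)$.  Order all
nodes of $\Gamma_s v$, using orders that are conjugate under $\Gamma_s$.
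These replace any orientations.
\item Suppose $v$ is not oriented.  Orient all nodes of $\Gamma_s v$.
\end{enumerate}
Rule~(1) does not enlarge the orbit of the state.  When it does not apply,
either $d_v = 2$ or $P_v$ is primitive.  Thus rule~(2) enlarges the orbit by
a factor of at most $|P_v| \leq 16^{d_v - 1}$ for each node that it orders,
and the children of such a node never change again.  Rule~(3) costs a factor
of at most~2 for each node that it orients.  A node is oriented anew only
after a node has been inserted directly below it, so at most $2a$
orientations are ever chosen.  The process therefore stops after $O(a)$
steps, in a state of the required kind, and all the orbits have size at most
$64^a |Z|$.

To list the new orbit after a step, perform the step in all permitted ways on
all states of the old orbit, and split the result into orbits.  In rule~(2)
the permitted orders are those in the $\Gamma$-orbit of one pair
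$(s, \mbox{order at } v)$.  That orbit is listed by extending the order one
child at a time and splitting into orbits after each extension.
$\Cox$

\noindent{\sc Proof of Proposition}~\ref{pr:transport}:
Take $s$ from Lemma~\ref{lem:state} and put $H = \Gamma_s$.  List the internal
nodes in order of depth.  Let $H_{(j)}$ be the subgroup fixing all nodes of
depth at most $j$, and let $H_{<v}$ be the subgroup fixing all children of
the nodes that precede $v$.  If $v$ has depth $j$, then
$H_{<v} \trianglelefteq H_{(j)} \trianglelefteq H_v$.  So if $v$ is oriented,
$H_{<v}$ induces on its children either $\Alt(d_v)$ or the trivial group.
Call $v$ {\bf free} in the first case and {\bf bound} in the second.

A {\bf probe} at a node $u$ is a linear order of its children if
$\binom{d_u}{2} \leq a$, and is a single child otherwise.  There are at most
$2^a$ probes at $u$.  We claim that an oriented node $v$ is bound if and only
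if each of its children is fixed by $H_{v,t}$ for some probe $t$ at an
earlier node.  Only necessity needs proof.

Let $v$ be bound, and let $\rho : H_v \to \Alt(d_v)$ be the action on its
children.  Let $j$ be the largest integer, not exceeding the depth of $v$,
for which $\rho$ does not kill $M := H_{(j)} \cap H_v$.  Then
$\rho(M) = \Alt(d_v)$.  For each internal node $u$ of depth $j$ preceding
$v$, let $N_u$ be the kernel of $H_{u,v}$ on the children of $u$.  The
intersection of $M$ with all the $N_u$ is $H_{(j+1)} \cap H_v$ or $H_{<v}$,
so $\rho$ kills it.  By~$(*)$, $\rho$ kills $N_u \cap M$ for some $u$.  Since
$[N_u, M] \leq N_u \cap M$, the group $\rho(N_u)$ is central, hence trivial.

It follows that the group $R$ induced by $H_{u,v}$ on the children of $u$
maps onto $\Alt(d_v)$.  If probes at $u$ are linear orders, this proves the
claim.  Otherwise, note that $u$ is oriented because $R \neq 1$, and that $R$
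has index at most $a < \binom{d_u}{2}$ in $\Alt(d_u)$.  So $R$ is
$\Alt(d_u)$ or $\Alt(d_u - 1)$.  The map $R \to \Alt(d_v)$ is then an
isomorphism, and is induced by a bijection of points since $d_v \geq 9$.  The
claim follows.

We can therefore tell which nodes are free.  Given $s' \in \Gamma s$, we map
the tree of $s$ to that of $s'$, treating the children of each internal node
$v$ in turn.  Let $v'$ be the image of $v$.  If $v$ is ordered, follow the
orders.  If $v$ is free, use any bijection that preserves orientation.  If
$v$ is bound and $w$ is a child, take $t$ as in the claim.  Its image $t'$ is
already defined, and we send $w$ to the unique $w'$ for which $(s',v',t',w')$
is conjugate to $(s,v,t,w)$.  By induction, the partial map is always induced
by an element of $\Gamma$ taking $s$ to $s'$.

Generators for the action of $H$ are obtained by taking $s' = s$, using the
identity up to a free node, using a 3-cycle there, and then continuing as
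above.  Together with one map $s \to s'$ for each $s' \in \Gamma s$ over $z$,
they generate $\T(z,z)$.  A state $s' \in \Gamma s$ over $z'$ gives a member
of $\T(z,z')$.
$\Cox$

\section{The structure of primitive groups} \label{sec:structure}

This section is purely group theoretic.  We begin with the large pieces that
may survive when a bounded number of points are fixed.  Standard facts about
classical groups may be found in~\cite[Chapter~2]{KlL90}.

\begin{defn}
A {\bf geometry} is a triple $(W,I,S)$ of one of the following kinds, where
$r \geq 10$.
\begin{enumerate}[(i)]
\item $W$ is a set of size $r$, $I = \Sym(W)$ and $S = \Alt(W)$.
\item $W = E \setminus E_0$, where $E_0$ is a subspace, possibly zero, of
codimension $r$ in a finite vector space $E$.  The group $I$ is the pointwise
stabilizer of $E_0$ in $GL(E)$, and $S = I \cap SL(E)$.
\item $W = E \setminus \{0\}$, where $E$ is a finite symplectic, unitary or
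quadratic space that is an orthogonal sum of $r$ hyperbolic planes.  The group
$I$ is its isometry group, and $S$ is the derived group $Sp(E)$, $SU(E)$ or
$\Omega(E)$.
\end{enumerate}
\end{defn}

\begin{lem} \label{lem:det}
If $(W,I,S)$ is a geometry and $I$ acts on a finite set $D \supseteq W$, then
$I^\circ \leq S$.
\end{lem}

\noindent{\sc Proof:}
In case~(i) the determinant on $\C^W$ is the sign.  Otherwise let $\F_q$ be
the field of scalars.  Choose coordinates on $E$, and let $w_1, w_2, \ldots$
be the vectors whose first nonzero coordinate is~1.  For $g \in GL(E)$ write
$gw_i = t_i w_{\sigma(i)}$.  The map $g \mapsto \prod_i t_i$ is a homomorphism
sending $\mathrm{diag}(1, \ldots, 1, t)$ to $t$, so it is the determinant.
For a character $\lambda$ of $\F_q^\times$, consider the functions on $W$ with
$\varphi(tw) = \lambda(t)^{-1}\varphi(w)$.  On this submodule $g \in I$ has
determinant $\mathrm{sgn}(\sigma)\lambda(\det g)$.  Varying $\lambda$ gives
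$I^\circ \leq SL(E)$.  It remains to treat a quadratic form $Q$, with polar
form $B$.

Let $q$ be odd, so that $|I:S| = 4$.  For $c \neq 0$, let the reflection in a
vector $u$ act on $\{ Q = c \}$.  Negation pairs off its transpositions, except
for one that lies in the line of $u$, if there is one.  So the reflection is
odd exactly when $c/Q(u)$ is a square.  A square $c$ and a nonsquare $c$ thus
give independent sign characters, and their common kernel is $S$.

Let $q$ be even, so that $|I:S| = 2$.  It is enough to find a submodule of
$\C^E$ with nontrivial determinant.  Put $\chi(t) = (-1)^{\mathrm{Tr}\,t}$,
with the trace taken to $\F_2$, and choose $c$ with $\chi(1/c) = -1$.  The
operator
$$(\Phi\varphi)(x) := |E|^{-1/2} \sum_{y \in E}
  \chi\big(B(x,y) + cQ(y)\big)\,\varphi(y)$$
is real orthogonal and commutes with $I$.  It normalizes the finite irreducible
group generated by translations and by multiplications by characters of $E$.
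Hence some power of it is a scalar, necessarily $\pm 1$, and its eigenvalues
are roots of unity.  Since $E$ is hyperbolic, $\tr \Phi = 1$.  Let
$\tau x = x + B(x,u)u$ be a reflection, with $Q(u) = 1$.  Using
$\chi(t^2) = \chi(t)$, we find
$$\tr(\tau\Phi) = |E|^{-1/2}\sum_x \chi\big(B(x,u) + cQ(x)\big)
 = |E|^{-1/2}\sum_x \chi\big(cQ(x + u/c) + 1/c\big) = -1 .$$
So $\Phi$ has trace~1 on the $(-1)$-eigenspace of $\tau$.  As $1/2$ is not an
algebraic integer, some eigenvalue of $\Phi$ has odd multiplicity there.  On
the corresponding eigenspace of $\Phi$ in $\C^E$, the determinant of $\tau$ is
$-1$.
$\Cox$

Now let $G$ be any primitive group on $\Omega$.  By the O'Nan--Scott
theorem~\cite{LPS88} there is a $G$-invariant decomposition
\begin{equation} \label{eq:product}
\Omega = \prod_{y \in Y} \Delta_y, \qquad |\Delta_y| = d, \qquad n = d^{|Y|},
\end{equation}
possibly with $|Y| = 1$, having the following properties.  The group $G$ acts
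on $X := \bigsqcup_y \Delta_y$ and is transitive on $Y$.  It contains a direct
product of transitive groups $B_y \leq \Sym(\Delta_y)$.  The group $P$ induced
by $G_y$ on $\Delta = \Delta_y$ is primitive, and is almost simple with socle
$B_y$, or of diagonal type, or affine with a point stabilizer that is a
primitive linear group.  (For affine $G$, use a finest system of linear
imprimitivity.  Diagonal type includes groups with socle $T \times T$ acting on
a simple group $T$, and these are the groups $P$ of twisted wreath products.)

We quote three consequences of the classification.  A base is a tuple with
trivial stabilizer, and ``bounded'' always means bounded by an absolute
constant.

\begin{enumerate}[(F1)]
\item A primitive group $P$ of degree $d$ has a base of size at most
$2\log|P|/\log d + 24$ \cite[Theorem~1.1]{HLM19}.
\item An almost simple primitive group has a base of bounded size, unless it is
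an alternating or symmetric group acting on subsets or uniform partitions, or a
classical group in a subspace action~\cite{LS99}.  The subspace actions are
those on an orbit of totally singular, nondegenerate or one-dimensional
subspaces (arbitrary subspaces for linear groups); those of linear groups on
nested or complementary pairs of subspaces of complementary dimensions; and
those of symplectic groups in characteristic~2 on the quadratic forms of one
type \cite[Section~3]{HLM19}.
\item Let $H$ be a primitive linear group over a prime field, and take $q$
maximal with $H \leq \Gamma L_\nu(q)$.  Then
$H \cap GL_\nu(q) \leq H_0 \otimes H_1 \otimes \cdots \otimes H_t$, with
$t \geq 0$, $H_i \leq GL_{\nu_i}(q)$ and $\nu = \prod \nu_i$.  Here $H_0$ has a
base of bounded size.  For $i \geq 1$, the group $H_i$ normalizes a quasisimple
group $N_i \leq H \cap H_i$, which is alternating on its fully deleted
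permutation module, or classical over a subfield on its natural module
\cite[Theorem~1]{LS14}.
\end{enumerate}

\begin{prop} \label{pr:structure}
There is an absolute constant $b$ for which the following holds.  There are a
tuple $z \in \Omega^b$, with coordinates $z_y \in \Delta_y^b$, and sets
$A_y \subseteq \Delta_y$, each a union of at most $b$ orbits of $G_{z_y}$ and of
size at most $b\log d$, such that $A := Y \cup \bigcup_y A_y$ satisfies
{\rm (I)} or {\rm (II)}.
\begin{enumerate}[\rm (I)]
\item Only the identity of $G_z$ fixes $A$ pointwise.
\item There is a set $Y_0 \subseteq Y$, and for each $y \in Y_0$ a geometry
$(W_y, I_y, S_y)$, an action of $I_y$ on $\Delta_y$, and an $I_y$-equivariant
identification of $W_y$ with a subset of $\Delta_y^2$, such that:
\begin{enumerate}[\rm (a)]
\item $G_{z,y}$ preserves $W_y$ and induces on it a subgroup of $I_y$, and the
groups $I_y$ and $S_y$ have the same orbits on $\Delta_y^8$;
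\item each element of $S_y$ is induced on $\Delta_y$ by an element of $G_z$
that fixes pointwise $A$ and every $\Delta_{y'}$ with
$y' \in Y_0 \setminus \{y\}$;
\item for distinct $x, x' \in X$ there is an
$a \in A \cup \bigcup_{y \in Y_0} W_y$ with $x' \notin G_{z,a}\,x$.
\end{enumerate}
\end{enumerate}
\end{prop}

\noindent{\sc Proof:}
While working in one coordinate we drop the index $y$, and we regard $\Delta$ as
the diagonal of $\Delta^2$.  In~(c) we need only treat $x, x'$ in the same
$\Delta_y$, since otherwise some $a \in Y$ will do.

Call $P$ {\bf small} if, for some tuple $z$ of bounded length, $P_z$ is faithful
on a union of boundedly many orbits, of total size $O(\log d)$.  If $P$ is
small, then (I) holds.  Fix a large absolute constant $C$.  By~(F1), $P$ is
small when $|P| \leq d^C$, so assume that $|P| > d^C$.

\medskip
\noindent\underline{Diagonal type.}
Here $\Delta = T^l/\mathrm{diag}(T)$, and $P$ permutes the $l$ simple factors
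primitively if $l > 2$.  By~\cite{PS80}, our assumption forces $l$ to be large
and $P$ to induce at least $\Alt(l)$ on them.  The stabilizer of the trivial
coset $\delta$ lies in $\Aut(T) \times \Sym(l)$, and contains $\Alt(l)$ because
$\Out(T)$ is solvable.  Let $t^{(i)}$ be the coset of the tuple with $t$ in place
$i$ and 1 elsewhere.  Take generators $s, t$ of $T$ and put
$z = (\delta, s^{(1)}, t^{(1)})$.  Then $P_z$ is $\Alt(l-1)$ or $\Sym(l-1)$, and
is faithful on the orbit $\{ t^{(i)} : i \geq 2 \}$.  So $P$ is small.

\medskip
\noindent\underline{Alternating socle.}
Let the socle be $\Alt(m)$, with $m$ large.  Suppose first that $\Delta$
consists of partitions.  Then $m = O(\log d)$, and the parts have size at least~3
because $|P| > d^C$.  If $x$ and $x'$ lie in different parts of $\delta$, then
$\delta$ and $(x\,x')\delta$ determine $\{x,x'\}$.  Let 2 and 3 lie in one part
and 1 in another, and put $z = (\delta, (1\,2)\delta, (1\,3)\delta)$.  Then
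$P_z = P_{\delta,1,2,3}$, which has at most 12 orbits on $\{1, \ldots, m\}$.  Send
$x$ to $(2\,x)\delta$ if $x$ is in the part of~1, and to $(1\,x)\delta$ otherwise.
This map is $P_z$-equivariant and is injective on $\{3, \ldots, m\}$, so $P$ is
small.

Suppose that $\Delta$ consists of the $j$-subsets, with $j \leq m/2$, so that
$j \leq \log d$.  Take $\delta$ with $1 \in \delta$ and $m \notin \delta$, and put
$z = (\delta, (1\,m)\delta)$.  Then $P_z = P_{\delta,1,m}$.  Identify a point
$x \neq 1, m$ with $(x\,m)\delta$ if $x \in \delta$, and with $(1\,x)\delta$
otherwise.  If $j > m/100$, this shows that $P$ is small.  Otherwise let $Y_0 = Y$,
let $A_y = \delta \setminus \{1\}$, and let $W$ be the complement of
$\delta \cup \{m\}$.  Any eight $j$-sets are fixed by a transposition of $W$,
which gives~(a).  Property~(b) holds because $B_y \leq G$, and (c) holds because
a set is determined by its members.

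\medskip
\noindent\underline{Two remarks on classical groups.}
In the remaining instances of~(II) we take $A_y = \emptyset$.  There will be a
natural module $U = \F_q^m$, an integer $1 \leq j \leq m/1000$, and a subspace
$U_0$ of dimension at most $22j$.  Either $W = U \setminus U_0$, or
$W = U_1 \setminus \{0\}$ where $U = U_0 \oplus U_1$.  If there is a form, then
$U_1 = U_0^\perp$ is hyperbolic.  The group $I$ acts on $U$, fixing $U_0$
pointwise.

First, each point of $\Delta$ will be fixed by the pointwise stabilizer in $I$ of
some $j$ vectors and $j$ linear forms.  The pointwise stabilizer of $8j$ vectors
and $8j$ linear forms maps onto $I/S$.  Indeed, it contains dilatations of every
determinant in case~(ii), and the isometry group of a hyperbolic plane in
case~(iii).  This gives the second half of~(a).

Second, each point of $\Delta$ can be viewed as a tuple of functions on $U$, with
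vectors and subspaces replaced by their indicator functions.  If $x$ and $x'$
differ at $u \in U$, choose $w \in W$ with $u \in U_0 + \F_q w$.  Then $I_w$ fixes
$u$, so
\begin{equation} \label{eq:separate}
x' \notin I_w\,x .
\end{equation}

\medskip
\noindent\underline{Classical socle.}
The action is a subspace action.  After passing to perpendicular spaces or to the
dual, $\Delta$ consists of $j$-spaces $L$ with $j \leq m/2$, or of pairs
$(L, \hat L)$ with $\dim L = \operatorname{codim} \hat L = j \leq m/2$, or of
quadratic forms, in which case we put $j = 1$.  The order formulas give
$\log|P|/\log d = O(m/j)$, so $j \leq m/1000$ when $C$ is large.  Every element of
$P$ is induced by a semilinear similarity of $U$, or, in the case of pairs,
possibly by a duality.  It suffices to find $z$ with $S \leq P_z \leq I$ and an
equivariant injection $W \to \Delta^2$.  Then (II) holds with $Y_0 = Y$, by the
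two remarks and the inclusions $S \leq B_y \leq G$.

Consider subspaces.  By Witt's theorem and the argument of the first remark,
$\Delta$ is a full isometry class.  Let $U_0$ be the sum of $10j$ hyperbolic planes
and the anisotropic part of $U$.  In the linear case let $\dim U_0 = 20j$, and
regard the form as zero.  Given a totally singular $j$-space $M \leq U_0$, choose
$L_1, L_2 \in \Delta$ inside $U_0 \cap M^\perp$ with $M + L_1 + L_2$ direct.  The
graph $L_i'$ of a linear isomorphism $L_i \to M$ is also in $\Delta$, and
$$M = (L_1 + L_1') \cap (L_2 + L_2') .$$
So we can fix $M$ by fixing four members of $\Delta$ inside $U_0$.  Boundedly many
such $M$ span $U_0$.  Now apply~(F1) to the projective group of semilinear
similarities of $U_0$, which is primitive on the totally singular $j$-spaces.  Its
order is $q^{O(j^2)}$ and its degree is at least $q^{j^2}$.  So fixing boundedly
many further $M$ forces an element to be scalar on $U_0$.  After rescaling, such an
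element lies in $I$.  This gives $z$.

To embed $W$, fix $L \in \Delta$ inside $U_0$ and a nonzero linear form $\lambda$
on $L$, and write $L[w] := \{ x + \lambda(x)w : x \in L \}$.  If there is a form,
take a hyperbolic plane in $U_0 \cap L^\perp$.  Choose $w'$ in it, depending only
on the norm of $w$, so that $w + w'$ is singular, and send $w$ to $L[w + w']$.  In
the linear case, where $W = U \setminus U_0$, send $w$ to $(L[w], L'[w])$, where
$L'$ is a second such subspace with $L \cap L' = 0$.  Both maps are equivariant and
injective.

For pairs, take $U = U_0 \oplus U_1$ with $\dim U_0 = 20j$, and form $z$ from pairs
with $L \leq U_0$ and $\hat L \geq U_1$.  Two pairs with the same $L$ and different
$\hat L$ exclude dualities.  Add pairs whose first members are the subspaces used
above, and pairs whose second members intersect in $U_1$.  Then
$SL(U_1) \leq P_z \leq GL(U_1)$.  Fix one such pair, and a linear form $\lambda$
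that vanishes on $U_1$ but not on $L$.  Send $w \in U_1 \setminus \{0\}$ to the
image of the pair under $x \mapsto x + \lambda(x)w$.

For quadratic forms, fix $Q \in \Delta$, with polar form $B$.  The members of
$\Delta$ are the forms $Q_v = Q + B(\cdot,v)^2$ with $\mathrm{Tr}\,Q(v) = 0$, and
$P_Q$ permutes them as it permutes the vectors $v$.  Take a nondegenerate $U_0$ of
dimension~6 with $U_0^\perp$ hyperbolic for $Q$.  Let $v_1, \ldots, v_6$ be a basis
of singular vectors of $U_0$ and let $\mu$ generate $\F_q^\times$.  Put
$z = (Q, Q_{v_1}, \ldots, Q_{v_6}, Q_{\mu v_1})$.  Use the orthogonal geometry on
$U_0^\perp$, and send $w$ to $Q_{w+w'}$, with $w' \in U_0$ chosen as before.

\medskip
\noindent\underline{Affine type.}
Here $P = \Delta \rtimes P_0$, with $\Delta$ a vector space over $\F_p$.  Apply~(F3)
to $P_0$, with $\nu_1 \geq \nu_2 \geq \cdots \geq 2$.  Since
$\nu_i^2 \leq \nu/2^{i-2}$ for $i \geq 2$, the factors other than $H_1$ have total
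order $d^{O(1)}$.  So $t \geq 1$, and $N := N_1$ satisfies
\begin{equation} \label{eq:index}
|P_0 : N| \leq d^{O(1)} < |N/Z(N)|
\end{equation}
when $C$ is large.  Any other conjugate of the component $N$ would commute with it,
contrary to~\eqref{eq:index}, so $N \trianglelefteq P_0$.  As an $\F_p N$-module,
$\Delta = U^j$, where $U$ is the natural module of $N$.  From now on $\F_q$ denotes
$\End_N(U)$.  Comparing $|N|$ with $d$ gives $j \leq (\dim U)/1000$.

The ring $\E := \End_N(\Delta) \cong M_j(\F_q)$ has two generators $\alpha, \beta$.
Let $v \in U^j$ have linearly independent entries, so that an element of $\E$ is
determined by its value at $v$.  If $h \in P_0$ fixes $v$, $\alpha v$ and $\beta v$,
then $h\alpha h^{-1}v = \alpha v$, and likewise for $\beta$.  Hence $h$ centralizes
$\E$.  It therefore acts on all entries of $U^j$ by one element of $GL(U)$, which
normalizes $N$.  We always include $0, v, \alpha v, \beta v$ in $z$.

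Suppose $N = \Alt(m)$.  Its normalizer in $GL(U)$ is $\F_p^\times \times \Sym(m)$.
Let $u_i \in U$ be the image of $e_i - e_m$.  Take $v = (u_1, \ldots, u_j)$, and add
$(u_{j+1}, 0, \ldots, 0)$ to $z$.  Then $P_z$ is the alternating or symmetric group
on $\{j+2, \ldots, m-1\}$.  It is faithful on the orbit of
$(u_{j+2}, 0, \ldots, 0)$, and $m = O(\log d)$, so $P$ is small.

Suppose $N$ is classical.  Now we must consider all coordinates together.  Let
$G_0$ be the stabilizer of $0 \in \Omega$, and let $H$ be its kernel on $Y$.  The
image of $H$ in $P_0$ is normal, so it either centralizes $N$ or contains $N$.  In
the first case it lies in $\E$.  Fixing $0$ and $v$ in each coordinate then
gives~(I).

In the second case put $\Lambda = H \cap \prod_y N_y$.  The quotient $H/\Lambda$
embeds in a power of $P_0/N$, so by~\eqref{eq:index} it has no section $N/Z(N)$.
Hence $\Lambda$ projects onto each $N_y$.  A subdirect product of nonabelian simple
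groups is a direct product of full diagonal subgroups.  Also, every automorphism of
$N/Z(N)$ is induced by a semilinear map of $U$, possibly composed with duality in the
linear case.  It follows that there is a partition of $Y$ into classes $\gamma$ with
$$[\Lambda,\Lambda] = \prod_\gamma N_\gamma \trianglelefteq G_0 .$$
Here $N_\gamma \cong N$ acts trivially on the coordinates outside $\gamma$.  For
$y \in \gamma$, the $\F_p N_\gamma$-module $\Delta_y$ is $U^j$ or, in the linear case,
possibly $(U^*)^j$.  Let $Y_0$ contain one index from each class, and choose the
notation so that this index has type $U^j$.

Fix $\gamma$.  Let $U_0$ be the sum of $j$ hyperbolic planes and the anisotropic part
of $U$, or any $j$-space in the linear case.  In each coordinate of type $U^j$ take
$v \in U_0^j$, and add to $z_y$ four vectors of $U_0^j$ whose entries span $U_0$.  If
type $(U^*)^j$ occurs, fix a complement $U_1$ of $U_0$, and do the same in those
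coordinates with the annihilator of $U_1$ in place of $U_0$.  Take
$W = U \setminus U_0$ in the linear case when only one type occurs, and
$W = U_1 \setminus \{0\}$ otherwise.  Embed $W$ by $w \mapsto (w, 0, \ldots, 0)$.
Then $N_\gamma \cap G_z = S$, which gives~(b).

Let $y \in \gamma \cap Y_0$ and $h \in G_{z,y}$.  Then $h$ acts on $\Delta_y$ through
some $h_y \in GL(U)$ that normalizes $N$ and fixes $U_0$ pointwise.  If there is a
form, $h_y$ is therefore an isometry.  If both types occur, $h_y$ normalizes
$N_\gamma \cap G_z$ and so preserves $[U,S] = U_1$.  Thus $h_y \in I$, which
gives~(a).  Suppose $h$ also fixes $y' \in \gamma$.  Then $h_y$ and $h_{y'}$ induce the
same automorphism of $N_\gamma$, so $h_{y'}$ is a scalar multiple of $h_y$ or of its
contragredient.  The scalar is~1, because both maps fix $U_0$, or both fix the
annihilator of $U_1$.  So $h$ acts on $\Delta_{y'}$ as the element $h_y$ of $I$ does,
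and (c) follows from~\eqref{eq:separate}.
$\Cox$

\section{Primitive Galois groups} \label{sec:main}

In this section we prove Theorem~\ref{th:main}.  A transitive group is primitive if
and only if each of its orbits on pairs of distinct points is a connected graph.  We
can test this, so assume that $G$ is primitive.

\begin{lem} \label{lem:product}
In polynomial time one can list $G$-invariant product decompositions of $\Omega$, one
of which is~\eqref{eq:product}.
\end{lem}

\noindent{\sc Proof:}
Take two points that differ in exactly one coordinate of~\eqref{eq:product}.  Their
orbit, as an unordered pair, is a connected graph.  Because $\prod_y B_y \leq G$, it is
a Cartesian product of graphs on the sets $\Delta_y$.  A connected graph has a unique
finest Cartesian decomposition, and every other one arises by grouping its factors
\cite[Chapter~6]{HIK11}.  The finest one can be found in polynomial time~\cite{FHS85}.

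Find it for each orbit of $G$ on unordered pairs.  It has at most $\log n$ factors.
Each set of factors partitions $\Omega$ according to the corresponding coordinates.
These partitions, at most $n$ in number, form an invariant family of objects.  Keep
each orbit of partitions that gives a product decomposition.
$\Cox$

We carry out what follows for every decomposition on the list.  The sets $Y$ and $X$
are Galois sets.  A {\bf guess} is an object
$$\phi = \big(z, A, Y_0, (R_y)_{y \in Y_0}\big),$$
where $z$ and $A$ have the form described in Proposition~\ref{pr:structure},
$Y_0 \subseteq Y$, and $R_y$ is an orbit of $G_{z,y}$ on $\Delta_y^8$.  There are
$d^{O(1)}$ choices for each $y$, so there are $n^{O(1)}$ guesses.  We can list them, and
they form a Galois set.  Since $|A| \leq (b+1)\log n$, Proposition~\ref{pr:transport}
runs in polynomial time on the sets $A$.

Fix a guess and an index $y \in Y_0$.  Call the elements of $\Delta_y^2$ {\bf symbols},
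and call ordered pairs of symbols {\bf letters}.  Thus $R_y$ is a set of pairs of
letters.  Color each triple $(\xi,\eta,\zeta)$ of symbols by the $G$-orbit of
$(z,\xi,\eta,\zeta)$.  Say that $\xi$ and $\eta$ {\bf determine} $\zeta$ if
$G_{z,\xi,\eta}$ fixes $\zeta$.  This depends only on the color, and it means that no
other symbol completes $\xi, \eta$ to a triple of that color.  The {\bf closure} of a set
of symbols is obtained by repeatedly adding symbols determined by two, possibly equal,
that are already present.  Let $D_{\phi,y}$ be the closure of the set of symbols
occurring in $R_y$.

An {\bf isomorphism} $D_{\phi,y} \to D_{\phi',y'}$ is a bijection that preserves colors
and carries $R_y$ to $R'_{y'}$.  Each $g \in G$ induces an isomorphism
$D_{\phi,y} \to D_{g\phi,gy}$.

Call a guess {\bf correct} if $z$, $A$ and $Y_0$ satisfy~(II), and the sets $R_y$ are as
follows.  For a geometry of kind~(i) or~(ii), $R_y$ consists of the pairs of letters
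$((w,w),(w',w'))$ with $w, w' \in W_y$ distinct, or independent modulo $E_0$,
respectively.  For kind~(iii), it consists of the pairs of mutually orthogonal
hyperbolic pairs.  Each of these sets is a single orbit of both $S_y$ and $I_y$, and
hence of $G_{z,y}$.

\begin{lem} \label{lem:greedy}
There is a polynomial-time procedure that either rejects $(\phi,y)$, or finds the full
automorphism group of $D_{\phi,y}$ and an isomorphism to $D_{\phi',y'}$ for each conjugate
$(\phi',y')$.  If $\phi$ is correct, then the procedure does not reject,
$W_y \subseteq D_{\phi,y}$, and the automorphism group is $I_y$.
\end{lem}

\noindent{\sc Proof:}
Write $D = D_{\phi,y}$.  An isomorphism is determined by its values on a set with closure
$D$.  Given proposed values, we can construct it or refute it by following the closure
process.  Call a sequence $x_1, x_2, \ldots$ of letters occurring in $R_y$
{\bf admissible} if $(x_i,x_k) \in R_y$ whenever $i < k$, and no $x_i$ has both of its
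symbols in the closure of the earlier ones.

Build a maximal admissible sequence $(x_k)$ greedily, and check that its closure is $D$.
For each $i$ and each $x$ such that $(x_1, \ldots, x_{i-1}, x)$ is admissible, complete
the latter greedily, and find the automorphism carrying $(x_k)$ to the result.  Likewise
build a maximal admissible sequence in each $D_{\phi',y'}$, and find the isomorphism
carrying $(x_k)$ to it.  Reject if any step fails.  Automorphisms preserve admissibility.
So if no step fails, we have coset representatives for the entire chain of stabilizers of
$x_1, x_2, \ldots$, and these generate $\Aut(D)$.

Now let $\phi$ be correct.  By~(a) and~(b), $I_y$ preserves the colors and $R_y$.  Hence an
element of $I_y$ that fixes some symbols fixes their closure.  In a vector space, by~(a),
two vectors of $W_y$ determine every vector of $W_y$ in their span (modulo $E_0$, for
kind~(ii)).  Therefore the maximal admissible sequences are the bases of $E$ modulo $E_0$
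for kind~(ii), and the hyperbolic bases for kind~(iii).  For kind~(i) they are either all
the enumerations of $W_y$, or all the enumerations omitting one point, which then lies in
the closure.  In each case every maximal sequence has closure $D \supseteq W_y$, and $I_y$
permutes these sequences transitively.  So no step fails, and $\Aut(D) = I_y$.
$\Cox$

\noindent{\sc Proof of Theorem}~\ref{th:main}:
We first look for a pair $s = (z,A)$ satisfying~(I).  Apply
Proposition~\ref{pr:transport}, with the sets $A$, to the Galois set of all $s$ and to the
Galois set of all $(s,\omega)$ with $\omega \in \Omega$.  Property~(I) says that the
identity lies in no $\T((s,\omega),(s,\omega'))$ with $\omega \neq \omega'$, so we can test
it.  If it holds, then $g \in G$ can be recovered from $gs$ and $g|_A$: the point $g\omega$
is the unique $\omega'$ with
$$g|_A \in \T\big((s,\omega),(gs,\omega')\big) .$$
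Doing this for generators of $\T(s,s)$ and for one member of each nonempty $\T(s,s')$ gives
generators of $G$.

Suppose that no such pair exists for any decomposition on the list.  By
Proposition~\ref{pr:structure}, some guess is correct.  We will show how to discard a given
guess or else obtain from it a group containing $G$, in such a way that a correct guess gives
$G$ itself.  The smallest group obtained is then $G$.

Run Lemma~\ref{lem:greedy} on one representative of each orbit of pairs $(\phi,y)$.  If it
rejects, discard the orbit of $\phi$.  Otherwise let $D$ be an abstract copy of the
representative structure, and put $J = \Aut(D)$.  Discard the orbit also if
$|J:J^\circ| > |D|$.  For a correct guess, $J^\circ = S_y$ by Lemma~\ref{lem:det} and the
perfectness of $S_y$, so this does not happen.  An {\bf orientation} of $D_{\phi,y}$ is a
coset $\psi J^\circ$ of isomorphisms $\psi : D \to D_{\phi,y}$.  By Lemma~\ref{lem:orient},
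the orientations form a Galois set.  An oriented guess $\hat\phi$ is a guess together with an
orientation for each $y \in Y_0$.  Each guess has at most $d^{2|Y|} = n^2$ of these, so the
oriented guesses also form a Galois set of polynomial size.

Fix $\hat\phi$, and put $\Sigma_\phi := A \sqcup \bigsqcup_{y \in Y_0} D_{\phi,y}$.  For
$\hat\phi'$ conjugate to $\hat\phi$, let $\B(\hat\phi')$ be the set of bijections
$\beta : \Sigma_\phi \to \Sigma_{\phi'}$ such that
\begin{itemize}
\item $\beta|_A \in \T(\hat\phi,\hat\phi')$, and
\item $\beta$ maps each $D_{\phi,y}$ to $D_{\phi',\beta y}$ by an isomorphism that preserves
orientation.
\end{itemize}
Proposition~\ref{pr:transport} and Lemma~\ref{lem:greedy} give generators for the group
$\B(\hat\phi)$ and a representative of each coset $\B(\hat\phi')$.  Every $g \in G$ restricts
to a member of $\B(g\hat\phi)$.

For a correct guess there are no other members.  Indeed, given $\beta \in \B(\hat\phi')$,
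choose $g \in G$ that takes $\hat\phi$ to $\hat\phi'$ and agrees with $\beta$ on $A$.  Then
$g^{-1}\beta$ is trivial on $A$ and acts on each $D_{\phi,y}$ as an element of $S_y$.  By~(b),
it is the restriction of an element of $G$ fixing $\hat\phi$.

It remains to pass from $\Sigma_\phi$ to $X$.  Discard the guess unless the points $x \in X$
are distinguished by the families of orbits $\big(G \cdot (z,a,x)\big)_{a \in \Sigma_\phi}$.
A correct guess passes, by~(c).  For $\beta \in \B(\hat\phi')$ there is then at most one
permutation $\tilde\beta$ of $X$ such that
$$(z', \beta a, \tilde\beta x) \in G \cdot (z,a,x) \qquad
  \mbox{for all } a \in \Sigma_\phi, \ x \in X ,$$
where $z'$ is the tuple of $\phi'$.  We can find it if it exists.  Since
$Y \subseteq \Sigma_\phi$, it permutes the sets $\Delta_y$, and so it acts on $\Omega$.  If
$\beta$ is the restriction of $g \in G$ and $\hat\phi' = g\hat\phi$, then $\tilde\beta = g$.
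Discard the guess unless $\tilde\beta$ exists for all our generators and representatives.
Otherwise return the group generated by these permutations.

By uniqueness, $\widetilde{\beta\beta_0} = \tilde\beta\tilde\beta_0$ for
$\beta_0 \in \B(\hat\phi)$.  The returned group therefore contains $\tilde\beta$ for every
member $\beta$ of every $\B(\hat\phi')$, and so it contains $G$.  A correct guess is never
discarded, and all the permutations it returns lie in $G$.

Lemmas~\ref{lem:code} and~\ref{lem:orient} and Proposition~\ref{pr:transport} have been nested
only to bounded depth, so the total time is polynomial.
$\Cox$

\section{Computation of the composition factors} \label{sec:factors}

In this section we prove Theorem~\ref{th:factors}.  A {\bf factor} of a group $H$ will mean a
simple direct factor $T$ of a nonabelian chief factor $M/M_0$.  Factors that correspond under
an $H$-isomorphism of chief factors are identified.  By the Jordan--H\"older theorem, every
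chief series displays each factor exactly once, and the factors account for the nonabelian
composition factors with their multiplicities.  A subgroup that normalizes $T$ {\bf covers}
$T$ if it induces all inner automorphisms of $T$.

Suppose that $H$ permutes some disjoint sets $\Delta_v$, that $M$ preserves each of them, and
that the kernel of $M$ on their union lies in $M_0$.  By~$(*)$, the projection $M \to T$
factors through the action on one $\Delta_v$.  We say that $T$ is {\bf visible} at $v$.  It is
then a factor of the group induced by $H_v$ on $\Delta_v$, and whether a subgroup of $H_v$
normalizes or covers $T$ can be read off there.

In particular, take an $H$-invariant tree that is maximal under inclusion.  Each of its local
groups $P_v$ is primitive or has degree~2.  Refining the series of subgroups $H_{(j)}$ to a
chief series shows that every factor of a permutation group $H$ is visible on the children of
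some node.

\begin{lem} \label{lem:break}
There is an absolute constant $c$ such that, for every factor $T$ of a primitive group $G$, the
stabilizer of some $c$-tuple normalizes $T$ and does not cover it.
\end{lem}

\noindent{\sc Proof:}
Use~\eqref{eq:product}.  The stabilizer of two points preserves the set of coordinates in which
they differ.  So a bounded tuple can be made to record any coloring of $Y$ with boundedly many
colors.

Suppose $T$ is a factor of the group induced on $Y$.  It is visible at a node $v$ of a maximal
invariant tree on $Y$.  Mark $v$.  If $P_v$ is alternating or symmetric, mark one child of $v$
as well.  Otherwise color the children so that no nonidentity element of $P_v$ preserves the
coloring.  Boundedly many colors suffice, since all but finitely many such primitive groups have
a subset with trivial stabilizer~\cite{CNS84}.  Either way we are done.

Otherwise $T$ is visible on some $\Delta_y$.  Mark $y$, and argue in $P$.  If $|P| \leq d^C$, use
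a base.  If $P$ is almost simple, use one point.  In the other cases use the tuple $z$ from the
proof of Proposition~\ref{pr:structure}.  For diagonal type, $P_z$ centralizes the first simple
factor of the socle, which may be any prescribed one, and does not cover $\Alt(l)$.  For affine
type, $z = (0, v, \alpha v, \beta v)$ is enough.  The group $P_z$ normalizes the proper noncentral
subgroup $N_z$ of $N$, so it does not cover $N/Z(N)$.  Since $\Out(N)$ is solvable, all other
factors occur in $C_{P_0}(N) \subseteq \E$, which $P_z$ centralizes.
$\Cox$

\begin{lem} \label{lem:kernel}
Let a finite group $H$ act on a set $E$, and let $\rho : H \to \Aut(T)$ be a homomorphism, with $T$
nonabelian simple.  The kernel of $H$ on $E$ has image containing $T$ if and only if the stabilizer
of every tuple of at most $c$ points of $E$ does.
\end{lem}

\noindent{\sc Proof:}
Necessity is clear.  Suppose that $\rho(H)$ contains $T$ and that the image of the kernel does not.
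That image is normal in $\rho(H)$, hence trivial.  So $T$ is a factor of the group induced on $E$,
and it is visible at a node $v$ of a maximal invariant tree.  Apply Lemma~\ref{lem:break} to $P_v$,
and choose a point of $E$ in each of the resulting children of $v$.  The stabilizer of these points
does not cover $T$.
$\Cox$

\noindent{\sc Proof of Theorem}~\ref{th:factors}:
Rule~(1) of Lemma~\ref{lem:state}, used alone, builds a maximal $G$-invariant tree on $\Omega$ in
polynomial time, since only its nodes need be coded.  For each internal node $v$, compute $P_v$ by
Theorem~\ref{th:main} over the field $K(v)$ generated by the code of $v$ (the case $d_v = 2$ is
immediate).  Each $P_v$ is a section of $G$, and $G_{(j)}/G_{(j+1)}$ embeds in the product of the
groups $P_v$ at depth $j$.  So the primes dividing $|G|$ are those that divide some $|P_v|$.

Chief series, and centralizers of normal subgroups in quotient groups, can be computed in polynomial
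time~\cite{KaL90}.  For each factor $T \leq M/M_0$ of $P_v$, find its normalizer $\mathcal N$ and its
centralizer $\mathcal C$ in $P_v$, and find by search a tuple $z$ as in Lemma~\ref{lem:break}.  The
group $T \cong M\mathcal C/\mathcal C$ acts nontrivially on the set of $\mathcal C$-orbits in
$\mathcal N z$.  Let $\Theta$ be a maximal system of blocks in a nontrivial $T$-orbit.  Thus $\Theta$
is a primitive $T$-set whose points are sets of tuples.  Since $(P_v)_z \leq \mathcal N$, the
stabilizer of $\Theta$ in $P_v$ lies between $M\mathcal C$ and $\mathcal N$.  Its kernel on $\Theta$ is
$\mathcal C$.  Its index is polynomial, because $|\Out(T)| = O(\log|T|)$.

We can therefore list the $P_v$-orbit of $\Theta$, compute the field $F = K(v,\Theta)$, and make
$\Theta$ a Galois set over $F$.  For any given extension $F'$ of $F$, we can decide whether the absolute
Galois group of $F'$ covers $T$.  If it does, it is primitive on $\Theta$, and in the primitive case
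Theorem~\ref{th:main} computes its action.  By Lemma~\ref{lem:kernel}, we can then also decide whether
the kernel of this group on a given Galois set over $F'$ covers $T$.

Let $v$ have depth $j$, and let $E$ be the set of nodes of depth at most $j$.  The image of $G_{(j)}$
in $P_v$ is normal.  So either it centralizes $M/M_0$, or its intersection with $M$ maps onto $M/M_0$.
In the second case call $(v,T)$ {\bf live}.  This happens exactly when the kernel on $E$, over $F$,
covers $T$, so we can test it.  Each live pair gives a factor of $G_{(j)}/G_{(j+1)}$.  By visibility,
every factor of that group arises in this way.

It remains to remove repetitions.  Let $(v,T)$ and $(v',T')$ be live at depth $j$, with associated
$\Theta, F$ and $\Theta', F'$.  If they give the same factor, then an element of $G_{(j)}$ fixing
$\Theta'$ pointwise centralizes $T$, and vice versa.  If they give different factors, suppose that $T$
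occurs no higher than $T'$ in a chief series of $G_{(j)}/G_{(j+1)}$.  The preimage of $T$ in $G_{(j)}$
induces exactly the inner automorphisms of $T$, and centralizes $T'$.  So it preserves $\Theta$ and
fixes $E \cup \Theta'$ pointwise.  Thus the factors are different if and only if, over $FF'$, the
kernel on $E \cup \Theta'$ covers $T$ or the kernel on $E \cup \Theta$ covers $T'$.  We can test this as
well.  For each depth, output one group $T$ from each class of live pairs.
$\Cox$

\end{document}
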